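\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Obstruction flat circle bundles over projective space]{Obstruction flat circle bundles over projective space and smooth Cheng--Yau solutions on circular domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The complete K\"ahler--Einstein metric of a strongly pseudoconvex domain in $\C^m$ has a potential $-\log u$, and $u$ is smooth up to the boundary exactly when the boundary is obstruction flat. Among complete circular domains in $\C^2$, this property is known to characterize the ball. We show that the characterization fails in every higher dimension: for each $m\geq3$ there is a complete circular strongly pseudoconvex domain in $\C^m$, diffeomorphic to the ball, whose boundary is obstruction flat and not spherical. Equivalently, $\CP^n$, $n\geq 2$, carries an obstruction flat K\"ahler metric of nonconstant scalar curvature. The proof combines a formula for the obstruction function over an arbitrary K\"ahler surface with a mountain pass argument on $\CP^2$.
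\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\C^m$, $m\geq2$, be a bounded strongly pseudoconvex domain with smooth boundary. By a theorem of Cheng and Yau \cite{CY}, $\Omega$ has a complete K\"ahler--Einstein metric $-\ddb\log u$, where the positive function $u$, the \emph{Cheng--Yau solution}, satisfies
\begin{equation}\label{MA}
J(u):=(-1)^m\det\begin{pmatrix}u&u_{\bar k}\\ u_j&u_{j\bar k}\end{pmatrix}=1\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}
For the unit ball, $u=1-|z|^2$. On most domains $u$ has logarithmic singularities at the boundary. Fefferman \cite{Fe76} found smooth defining functions $\rho$ with $J(\rho)=1+O(\rho^{m+1})$, and Lee and Melrose \cite{LM} proved that
\[
u\sim\rho\sum_{k\geq0}\eta_k(\rho^{m+1}\log\rho)^k,\qquad \eta_k\in C^\infty(\overline\Omega).
\]
By the work of Graham \cite{Gr}, the \emph{obstruction function} $\eta_1|_{\partial\Omega}$ is a nonzero constant multiple of the boundary value of $(J(\rho)-1)/\rho^{m+1}$, and it vanishes identically if and only if $u\in C^\infty(\overline\Omega)$. It is a local CR invariant, and a hypersurface on which it vanishes is called \emph{obstruction flat}. Spherical hypersurfaces are obstruction flat, and some of them bound domains with nontrivial topology. The basic uniqueness question therefore takes the following form.

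\smallskip
\noindent(Q) \emph{If $\overline\Omega$ is diffeomorphic to the closed ball and $u\in C^\infty(\overline\Omega)$, is $\Omega$ biholomorphic to the ball?}
\smallskip

For $m=2$, an affirmative answer is a strong form of Ramadanov's conjecture; see \cite{CE1}. Ebenfelt \cite{Eb} proved it when the boundary has a transverse symmetry, in particular for complete circular domains. Curry and Ebenfelt \cite{CE1,CE2} treated boundaries with an arbitrary infinitesimal symmetry or with an approximately tangent holomorphic vector field, and they proved the rigidity of the $3$-sphere among abstract CR structures \cite{CE3}. Real ellipsoids are considered in \cite{GKLS}. For $m\geq3$, Hirachi has announced an affirmative answer for domains close to the ball (see the account in \cite[\S1]{EXX}).

Compact, non-spherical, obstruction flat hypersurfaces of dimension at least five do exist in other complex manifolds. Takeuchi \cite{Ta} showed that Sasakian $\eta$-Einstein manifolds are obstruction flat. Ebenfelt, Xiao and Xu \cite{EXX} studied the unit circle bundle $S(L)$ of a negative line bundle $(L,h)$ whose dual induces a K\"ahler metric $g$ on the base $M$. Following them, we call $g$ \emph{obstruction flat} if $S(L)$ is. They proved that metrics with constant Ricci eigenvalues are obstruction flat (see also \cite{Xi}), computed the obstruction function over surfaces of constant scalar curvature, and asked for a characterization of the compact obstruction flat hypersurfaces.

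The two settings meet when $L$ is the tautological bundle over $\CP^{m-1}$, for then $S(L)$ bounds a complete circular domain in $\C^m$. On projective space, however, a K\"ahler metric of constant scalar curvature is a Fubini--Study metric, so the constructions above yield only the ball. Our main result is that there are other solutions, and that the answer to (Q) is negative for all $m\geq3$.

\begin{thm}\label{thm1}
For every $m\geq3$ there is a bounded complete circular domain $\Omega\subset\C^m$ with smooth strongly pseudoconvex boundary such that
\begin{enumerate}
\item $\overline\Omega$ is diffeomorphic to the closed ball;
\item $\partial\Omega$ is obstruction flat, so that the Cheng--Yau solution belongs to $C^\infty(\overline\Omega)$;
\item $\partial\Omega$ is not spherical, and $\Omega$ is not biholomorphic to the ball.
\end{enumerate}
For $m=3$ the boundary is real analytic and, for some $f\in C^\infty[0,1]$, it is given by
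\begin{equation}\label{domain}
|z|^2\exp f\Bigl(\frac{|z_1^2+z_2^2+z_3^2|^2}{|z|^4}\Bigr)=1 .
\end{equation}
\end{thm}

In terms of K\"ahler metrics, the result reads as follows.

\begin{thm}\label{thm2}
For every $n\geq2$, the Fubini--Study class of $\CP^n$ contains an obstruction flat K\"ahler metric of nonconstant scalar curvature. For $n=2$ it can be chosen $\mathrm{SO}(3)$-invariant.
\end{thm}

\begin{rmk}
Together with \cite{Eb}, Theorem \ref{thm1} settles (Q) for complete circular domains: the answer is affirmative exactly when $m=2$. It also shows that the rigidity announced by Hirachi has no global counterpart, even among such domains. By Theorem \ref{thm2}, the converse of \cite[Theorem 1.1]{EXX} fails on $\CP^2$. We do not resolve (Q) for general domains in $\C^2$. For $m\geq3$ the obstruction function differs from the logarithmic coefficient of the Bergman kernel, and we make no claim about Ramadanov's conjecture.
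\end{rmk}

The proof starts from a formula for the obstruction function over an arbitrary K\"ahler surface. Write $\omega$ and $\Ric$ for the K\"ahler and Ricci forms, $dv=\omega^2/2$, $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$ and $|\partial f|^2=g^{j\bar k}f_jf_{\bar k}$. Let $R$ and $C$ be the sum and the product of the Ricci eigenvalues, that is, the scalar and the central curvature. Define functions $V$, $W$, $\mathcal Q$ by
\begin{equation}\label{VWQ}
\begin{split}
V&=-\Delta R-\tfrac23R^2+\tfrac32C,\\
W\,dv&=\bigl(\Delta V+RV+\tfrac29R^3\bigr)dv+\tfrac32\,\ddb R\wedge\Ric,\\
\mathcal Q\,dv&=\Delta W\,dv-\ddb V\wedge\Ric+\tfrac12(\ddb R)^2 .
\end{split}
\end{equation}

\begin{thm}\label{thm3}
A K\"ahler surface $(M,g)$ is obstruction flat if and only if $\mathcal Q=0$. If $M$ is compact, then the functional
\begin{equation}\label{I}
\mathcal I(\omega)=\int_M\Bigl(\frac12|\partial R|^2-\frac29R^3+\frac32RC\Bigr)dv
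\end{equation}
satisfies $\frac{d}{dt}\big|_{t=0}\,\mathcal I(\omega+t\,\ddb\phi)=-\int_M\phi\,\mathcal Q\,dv$ for every real $\phi\in C^\infty(M)$.
\end{thm}

\begin{rmk}
If $R$ is constant, then $\mathcal Q=\frac32(\Delta^2C+R^{j\bar k}C_{j\bar k})$, which recovers the criterion of \cite[Theorem 1.13]{EXX}. Hirachi, Marugame and Matsumoto \cite{HMM} proved that the obstruction function is the gradient of the total $Q'$-curvature of \cite{CaY,Hi}. The functional \eqref{I} plays that role here, but we derive it directly.
\end{rmk}

The Fubini--Study metric is a local minimum of $\mathcal I$, and we find a second critical point among the $\mathrm{SO}(3)$-invariant metrics on $\CP^2$ by the mountain pass method of Ambrosetti and Rabinowitz \cite{AR}. The difficulty is that $\mathcal I$ has cubic terms of the wrong sign and that metrics can degenerate while $\mathcal I$ stays bounded. One such degeneration, to the weighted projective plane $\mathbb P(1,1,4)$, is familiar from the work of Li and Sun \cite{LS}. We take as unknown the derivative of the scalar curvature with respect to a momentum coordinate. In this variable the metrics form a convex set. We show that, below the mountain pass level, $\mathcal I$ decreases radially near the boundary of a convex subset on which no degeneration occurs.

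The paper is arranged as follows. Theorem \ref{thm3} is proved in \S\ref{S2}. In \S\ref{S3} we reduce the problem on $\CP^2$ to one variable, and in \S\ref{S4} we prove Theorems \ref{thm1} and \ref{thm2}. The regularity of critical points is established in the Appendix.

\section{Proof of Theorem \ref{thm3}}\label{S2}

We construct a Fefferman defining function by a Legendre transform in the fiber variable, a standard device for K\"ahler metrics with a circle action (cf.\ \cite{PP}). Choose local coordinates $(z,\xi)$ on $L$ with $|(z,\xi)|_h^2=|\xi|^2e^{\psi(z)}$, so that $\omega=\ddb\psi$. Put $t=\log|\xi|^2$. Given real functions $a_1,a_2,a_3$ of $z$, write $\varepsilon=1/y$ and set
\[
\Psi(z,y)=y\psi+4\log y+\log\frac{\det g}{4}+4+\sum_{j=1}^3a_j\varepsilon^j,\qquad A=\sum_{j=1}^3(j+1)a_j\varepsilon^j .
\]
The equation $t=-\Psi_y$ reads $t+\psi=-4\varepsilon+O(\varepsilon^2)$. It determines $\varepsilon$ as a smooth defining function of $S(L)$, positive on the pseudoconvex side. Let
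\[
\Phi(z,t)=\Psi-y\Psi_y=\log\frac{y^4\det g}{4}+A,\qquad \rho=\bigl(64\,e^{t-\Phi}\bigr)^{1/4}.
\]
Then $\rho$ is a smooth positive multiple of $\varepsilon$. The Legendre relations are $\Phi_t=y$, $\Phi_{tt}=-1/\Psi_{yy}$ and $\Phi_{j\bar k}-\Phi_{jt}\Phi_{t\bar k}/\Phi_{tt}=\Psi_{j\bar k}$. Since $J(\rho)$ is $\rho^4$ times the determinant of the complex Hessian of $-\log\rho$, we get
\begin{equation}\label{Jrho}
J(\rho)=e^{-\Phi}\,\frac{\det(\Psi_{j\bar k})}{-\Psi_{yy}}=\frac{D}{(1-\frac14\varepsilon\partial_\varepsilon)e^{A}},
\qquad D\,dv=\frac12\Bigl(\omega-\varepsilon\Ric+\sum_{j=1}^3\varepsilon^{j+1}\ddb a_j\Bigr)^2 .
\end{equation}
Write $D=1+\sum_jD_j\varepsilon^j$. Then $D_1=-R$, $D_2=C+\Delta a_1$, and
\[
D_3\,dv=\Delta a_2\,dv-\ddb a_1\wedge\Ric,\qquad D_4\,dv=\Delta a_3\,dv-\ddb a_2\wedge\Ric+\tfrac12(\ddb a_1)^2 .
\]
The last denominator in the formula for $J(\rho)$ has no $\varepsilon^4$ term. It equals
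\[
1+\tfrac32a_1\varepsilon+\bigl(\tfrac32a_2+a_1^2\bigr)\varepsilon^2+\bigl(a_3+\tfrac32a_1a_2+\tfrac13a_1^3\bigr)\varepsilon^3+O(\varepsilon^5).
\]
Matching the coefficients of $\varepsilon,\varepsilon^2,\varepsilon^3$ with those of $D$ gives in turn
\[
a_1=-\tfrac23R,\qquad a_2=\tfrac49V,\qquad a_3=\tfrac49W .
\]
With this choice $D_4=\frac49\mathcal Q$ and $J(\rho)=1+\frac49\mathcal Q\,\varepsilon^4+O(\varepsilon^5)$. Graham's result quoted in \S1 now gives the first assertion.

For the second assertion, write
\[
\mathcal I=\int_M\tfrac12\,i\partial R\wedge\bar\partial R\wedge\omega-\tfrac29R^3\,dv+\tfrac34R\,\Ric^2 .
\]
If $\omega$ varies by $\ddb\phi$, then $dv$ varies by $\Delta\phi\,dv$ and $\Ric$ by $-\ddb\Delta\phi$. From $R\,dv=\Ric\wedge\,\omega$ we obtain
$\dot R\,dv=-(\Delta^2\phi+R\Delta\phi)\,dv+\ddb\phi\wedge\Ric$. The terms of $\dot{\mathcal I}$ that contain $\dot R$ add up to $\int V\dot R\,dv$. Hence, integrating by parts,
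\begin{align*}
\dot{\mathcal I}&=\int_MV\dot R\,dv+\tfrac12\,i\partial R\wedge\bar\partial R\wedge\ddb\phi-\tfrac29R^3\Delta\phi\,dv-\tfrac32R\,\ddb\Delta\phi\wedge\Ric\\
&=\int_M-W\Delta\phi\,dv+V\,\ddb\phi\wedge\Ric-\tfrac12\phi\,(\ddb R)^2=-\int_M\phi\,\mathcal Q\,dv .
\end{align*}
This proves Theorem \ref{thm3}. \qed

\section{Invariant K\"ahler metrics on $\CP^2$}\label{S3}

\subsection{Preliminaries}\label{S31}
The following description of invariant metrics is classical; cf.\ \cite{St}. Define $r\in[0,\infty]$ on $\CP^2$ by $\cosh r=|z|^2/|z_1^2+z_2^2+z_3^2|$. The level sets of $r$ are the orbits of $\mathrm{SO}(3)$. The orbit $r=0$ is $\mathbb{RP}^2$ and the orbit $r=\infty$ is a conic. Off the conic, $\omega_{FS}=\ddb\log\cosh r$. In the coordinates $z=(\sqrt{1-w^2}\cosh\zeta,\ i\sqrt{1-w^2}\sinh\zeta,\ w)$ we have $\cosh r=|1-w^2|\cosh(\zeta+\bar\zeta)+|w|^2$. Thus, for any function $\varphi$ of $r$, at points with $w=0$ and $r>0$,
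\begin{equation}\label{hess}
\ddb\varphi=\varphi_{rr}\,i\,d\zeta\wedge d\bar\zeta+\frac{\varphi_r}{\sinh r}\,i\,dw\wedge d\bar w .
\end{equation}

Let $\omega=\omega_{FS}+\ddb f(\cosh^{-2}r)$ be a K\"ahler form with $f\in C^\infty[0,1]$, and put $\varphi=\log\cosh r+f$. Then $x=\varphi_r$ increases from $0$ to $1$. We use $x$ as coordinate, denote $d/dx$ by a prime, and put $F=\varphi_r\varphi_{rr}$. By \eqref{hess}, $\omega^2/\omega_{FS}^2=F\cosh^3r/\sinh r$, so $\Ric=\ddb\log(\sinh r/F)$. If $P$ denotes the $r$-derivative of this Ricci potential, then
\begin{equation}\label{ode}
F'=x(\coth r-P),\qquad r(x)=\int_0^x\frac{\xi\,d\xi}{F(\xi)} .
\end{equation}
Here $P(0)=0$ and $P(1)=3$. For $\omega_{FS}$ one has $P=3x$ and $F=x-x^3$.

By \eqref{hess}, the Ricci eigenvalues are $p:=P/x$ and $P'=p+\delta$, where $\delta:=xp'$. Hence $R=2p+\delta$ and $C=p(p+\delta)$. The function $S:=R'=x^{-2}(x^2\delta)'$ determines $\delta$, $p$ and $P$:
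\begin{equation}\label{dpP}
\delta(x)=\frac1{x^2}\int_0^x\xi^2S\,d\xi,\qquad p(x)=3-\int_x^1\frac{\delta}{\xi}\,d\xi,\qquad P=xp .
\end{equation}
Moreover $|\partial R|^2=FS^2/x$. Since $(\ddb r)^2=0$, Stokes' theorem shows that $dv$ pushes forward to $\kappa_0\,x\,dx$, with $\kappa_0>0$ independent of $f$. A direct expansion gives
\[
x\bigl(-\tfrac29R^3+\tfrac32RC\bigr)=\tfrac{11}{18}(x^2p^3)'+x\bigl(\tfrac16p-\tfrac29\delta\bigr)\delta^2 .
\]
Consequently $\mathcal I(\omega)=\kappa_0\bigl(\frac{33}2+E\bigr)$, where
\begin{equation}\label{E}
E=\frac12\int_0^1FS^2\,dx+\int_0^1x\Bigl(\frac p6-\frac{2\delta}9\Bigr)\delta^2\,dx .
\end{equation}

\subsection{Recovering $F$ from $P$}
Let $\mathcal P$ be the set of $P\in C[0,1]$ with $P(0)=0$, $P(1)=3$ and
\[
F_0(x):=\int_x^1\xi\,(P-1)\,d\xi>0\quad\text{on }[0,1).
\]
It is convex, and open in the affine space defined by the two boundary values. A \emph{profile} of $P$ is a solution $F$ of \eqref{ode} such that $F/(x(1-x))$ is continuous and positive on $[0,1]$. We write $c=\coth r$ throughout.

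\begin{lemma}\label{profile}
Each $P\in\mathcal P$ has a unique profile $F$, and $F\leq F_0$. The map $P\mapsto F/(x(1-x))$ from $\mathcal P$ to $C[0,1]$ is $C^1$. If $|P|\leq M$ and $F_0\geq\eta(1-x)$ with $\eta>0$, then $F/(x(1-x))$ lies between two positive constants depending only on $M$ and $\eta$.
\end{lemma}

\begin{proof}
We begin with the bounds. A profile satisfies $F=F_0-\int_x^1\xi(c-1)\,d\xi$, and $c$ is decreasing. Thus
\[
(1-x)\bigl(\eta-(c-1)\bigr)\leq F\leq F_0\leq(M+1)(1-x).
\]
Define $r_0$ by $\coth r_0=1+\eta/2$, and $x_0\in(0,1)$ by $r(x_0)=r_0$. Then $F\asymp1-x$ on $[x_0,1]$. By \eqref{ode},
\begin{equation}\label{logF}
\frac{d}{dr}\log\frac{F}{\sinh r}=-P,\qquad x\,dx=F\,dr .
\end{equation}
So on $[0,x_0]$ we have $F\asymp\lambda r$ and $x^2\asymp\lambda r^2$, where $\lambda=F(x_0)$. At $x_0$ this gives $x_0^2\asymp\lambda\asymp1-x_0$. Hence all three quantities are comparable to $1$, and $F\asymp x(1-x)$.

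Put $T=\tanh r$ and $G=F/T$. A direct computation shows that $F$ is a profile if and only if $\gamma=G/(1-x)$ is continuous and positive on $[0,1]$ and
\begin{equation}\label{GT}
G(x)=\int_x^1\xi\Bigl(\frac PT-1\Bigr)d\xi,\qquad 1-T^2=e^{-I},\qquad I(x)=\int_0^x\frac{2\xi\,d\xi}{G}.
\end{equation}
In that case $G(0)=F'(0)^2$. The last two formulas define $x/T\in C[0,1]$ as a $C^1$ function of $\gamma$. The first becomes a fixed point equation $\gamma=\mathcal F(\gamma,P)$ with $\mathcal F$ of class $C^1$. The operator $\partial_\gamma\mathcal F$ is compact by the Arzel\`a--Ascoli theorem: the integration gives equicontinuity on $[0,1)$, and near $x=1$ the variation of $x/T$ is $O(Ie^{-I})$.

We claim that the linearization of \eqref{GT} with $P$ fixed has only the zero solution. On compact subintervals of $[0,1)$ it gives $|\dot G'(x)|\lesssim\sup_{[0,x]}|\dot G|$. So $\dot G(0)=0$ implies $\dot G=0$. If $\dot G(0)>0$, then $\dot F>0$ for small $x>0$, and
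\[
\dot F'=\frac{x}{\sinh^2r}\int_0^x\frac{\xi\dot F}{F^2}\,d\xi
\]
shows that $\dot F$ is increasing on $(0,1)$. This contradicts $\dot F(1)=0$ and proves the claim. The same argument gives uniqueness of profiles. Two profiles with the same $F'(0)$ coincide by Gronwall's inequality, and otherwise their difference is strictly monotone.

By the implicit function theorem, the set of $P\in\mathcal P$ that have a profile is open, and the dependence on $P$ is $C^1$. This set is closed in $\mathcal P$ by the bounds above, \eqref{GT} and the Arzel\`a--Ascoli theorem. It contains $3x$, so it is all of $\mathcal P$.
\end{proof}

\subsection{The functional on a Hilbert space}
Let $\mathcal H=L^2\bigl((0,1),\,x(1-x)\,dx\bigr)$. For $S\in\mathcal H$ define $\delta$, $p$, $P$ by \eqref{dpP}. We shall also use the weaker norm
\[
\|S\|_0^2=\int_0^1\bigl(x^2(1-x)S^2+x\delta^2\bigr)dx .
\]

\begin{lemma}\label{bounds}
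We have $|\delta|+|p-3|\lesssim x^{-1/2}(1-x)^{-1/4}\bigl(\int_0^1\xi^2(1-\xi)S^2d\xi\bigr)^{1/2}$, and
\begin{equation}\label{Pbounds}
(P'-3)^2\leq\frac{41}{108}\,\frac{\|S\|_0^2}{x(1-x)},\qquad (P-3x)^2\leq\frac{1-x^2}{2}\,\|S\|_0^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first and the last estimate follow from \eqref{dpP} and the Cauchy--Schwarz inequality. Next,
\[
P'-3=\frac{1+x^2}{2x^2}\int_0^x\xi^2S\,d\xi-\frac12\int_x^1(1-\xi^2)S\,d\xi .
\]
Hence $(P'-3)^2\leq\Gamma\,\|S\|_0^2$ with
\[
\Gamma=\frac{(1+x^2)^2}{4x^4}\int_0^x\frac{\xi^2\,d\xi}{1-\xi}+\frac14\int_x^1\frac{(1-\xi)(1+\xi)^2}{\xi^2}\,d\xi .
\]
Since $(1-\xi)(1+\xi)^2\leq\frac{32}{27}$, we get $x(1-x)\Gamma\leq\frac1{12}(1+x^2)^2+\frac8{27}(1-x)^2$. The right side is convex, and its values at $0$ and $1$ are $\frac{41}{108}$ and $\frac13$.
\end{proof}

Thus, if $S_j\to S$ weakly with respect to $\|\cdot\|_0$, then $P_j\to P$ uniformly, while $\delta_j$ and $p_j$ converge pointwise under the majorant of Lemma \ref{bounds}. For $S=0$, the function $F_0$ is
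\[
H_0(x):=\int_x^1\xi(3\xi-1)\,d\xi=\tfrac12(1-x)(1+x+2x^2).
\]
The difference $H_0-F_0$ is linear in $S$, and $F_0/H_0\to1$ as $x\to1$. Therefore
\[
\mu(S):=\max_{[0,1]}\bigl(1-F_0/H_0\bigr)
\]
is nonnegative, convex, positively homogeneous of degree one and Lipschitz on $\mathcal H$. Moreover $P\in\mathcal P$ if and only if $S$ lies in $\mathcal U:=\{S\in\mathcal H:\mu(S)<1\}$. By Lemmas \ref{profile} and \ref{bounds}, formula \eqref{E} defines a $C^1$ function $E$ on $\mathcal U$.

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{S4}

The theorems will follow from two propositions.

\begin{prop}\label{exist}
The functional $E$ has a critical point $S\in\mathcal U$ with $0<E(S)\leq13.6$.
\end{prop}

\begin{prop}\label{regular}
Every critical point of $E$ in $\mathcal U$ arises, as in \S\ref{S31}, from a K\"ahler form $\omega_{FS}+\ddb f(\cosh^{-2}r)$ on $\CP^2$ with $f\in C^\infty[0,1]$.
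\end{prop}

Proposition \ref{regular} is proved in the Appendix. The proof of Proposition \ref{exist} occupies \S\ref{S41}--\S\ref{S43}.

\subsection{The radial derivative of $E$}\label{S41}
Let $S\in\mathcal U$. Denote by a dot the derivative along the ray $tS$ at $t=1$, so that $\dot P=P-3x$, and put $H=F-\dot F$. The second integral in \eqref{E} is $\frac12\int x\delta^2dx$ plus a homogeneous cubic in $S$. Hence
\begin{equation}\label{AR}
3E(S)-dE(S)S=\tfrac12\,B(S),\qquad B(S):=\int_0^1\bigl(HS^2+x\delta^2\bigr)dx .
\end{equation}
Differentiating \eqref{ode}, we find $H(0)=H(1)=0$ and
\begin{equation}\label{H}
H'=x(Y-3x),\qquad Y:=c+\frac{\varrho-r}{\sinh^2r},\qquad \varrho:=r+\dot r=\int_0^x\frac{\xi H}{F^2}\,d\xi .
\end{equation}
Since $d\varrho/dr=H/F$, it follows that
\begin{equation}\label{Y}
\frac{dY}{dr}=\frac{H}{F\sinh^2r}+2-2cY .
\end{equation}

\begin{lemma}\label{lemA}
If $S\in\mathcal U$ and $\|S\|_0^2\leq84$, then $H\geq x^2(1-x)$. In particular, $B(S)\geq\|S\|_0^2$.
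\end{lemma}

\begin{proof}
The derivative of $H-x^2(1-x)$ is $x(Y-2)$. At a negative minimum of this function we would have $Y=2$ and $dY/dr\geq0$, and then \eqref{Y} would give $H\geq Z$, where
\[
Z:=2(2c-1)F\sinh^2r=\frac{2F}{\sigma},\qquad \sigma:=\frac{c^2-1}{2c-1}.
\]
It therefore suffices to show that $Z>x^2(1-x)$ on $(0,1)$.

Near $0$ we have $Z\sim4x^2$. Suppose that equality holds somewhere, and let $x\in(0,1)$ be the first such point. There $Z'\leq x(2-3x)$. By \eqref{ode},
\[
Z'=x\,\frac{2(2c-1)(c-P)+4(c^2-c+1)}{c^2-1}.
\]
Hence $y:=P(x)-1$ satisfies
\[
y\geq c+\frac{(c-2)^2}{2c-1}+\frac32x\sigma\geq c+\frac32x\sigma .
\]
Put $\kappa=(c+1)\sigma/4>0$, evaluated at $x$. The identity
\[
3c^2(2c-1)-4(c+1)^2(c-1)=(c-2)^2(2c+1)
\]
shows that $c^2\geq\frac{16}3\kappa$, and clearly $c\sigma\geq2\kappa$. Thus
\begin{equation}\label{y2}
y^2\geq\bigl(\tfrac{16}3+6x\bigr)\kappa .
\end{equation}

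Let $[x,x_1]\subset[x,1]$ be the largest interval on which $P\geq1$. By \eqref{ode},
$\bigl(F(c+1)\bigr)'=-x(c+1)(P-1)$. At the point $x$ we have $F(c+1)=2x^2(1-x)\kappa$. Integrating over $[x,x_1]$ and using $F\geq0$ and $c\geq1$, we obtain
\begin{equation}\label{upper}
\int_x^{x_1}(P-1)\,d\xi\leq x(1-x)\kappa .
\end{equation}

We now bound this integral from below. By \eqref{Pbounds}, $P'(\xi)\geq3-\sqrt{32/(\xi(1-\xi))}$. Write $\xi=1-(1-x)(1-s)^2$ with $0\leq s\leq1$. Then $\xi-x\geq(1-x)s$, and integration gives
\[
P(\xi)-1\geq y-bs,\qquad b:=\max\Bigl\{y,\ 8\sqrt2\,\sqrt{\frac{1-x}{x}}-3(1-x)\Bigr\}.
\]
Consequently
\[
\int_x^{x_1}(P-1)\,d\xi\geq2(1-x)\int_0^{y/b}(y-bs)(1-s)\,ds=(1-x)\frac{y^2}{b}\Bigl(1-\frac{y}{3b}\Bigr)\geq\frac23(1-x)\frac{y^2}b .
\]
Together with \eqref{y2} and \eqref{upper}, this yields
\begin{equation}\label{bx}
bx\geq\tfrac{32}9+4x .
\end{equation}

Neither of the two possible values of $b$ satisfies \eqref{bx}. First, by \eqref{Pbounds},
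\[
xy\leq2x+\sqrt{42}\,x\sqrt{1-x^2}\leq2x+\tfrac12\sqrt{42}<2x+\tfrac{32}9 .
\]
Second, let $q=\sqrt{x(1-x)}$. We have $-3q^2\leq\frac34-3q$ and $8\sqrt2-3<\frac{17}2$. Since $q^2+(x-\frac12)^2=\frac14$,
\[
8\sqrt2\,q-3q^2-4x\leq\tfrac{17}2q-4x+\tfrac34\leq\tfrac12\sqrt{(\tfrac{17}2)^2+16}-2+\tfrac34<3.5<\tfrac{32}9 .
\]
This contradiction proves the lemma.
\end{proof}

\subsection{Near the boundary of $\mathcal U$}\label{S42}
Where $r$ is large, $H$ satisfies a much better bound.

\begin{lemma}\label{lemB}
There is an absolute constant $K$ with the following property. If $S\in\mathcal U$ and $\|S\|_0^2\leq84$, then $H\geq H_0-Ke^{-r/2}$ at all points where $r\geq2$.
\end{lemma}

\begin{proof}
We regard all functions as functions of $r$ when convenient. By Lemma \ref{lemA}, $\varrho$ is nonnegative and increasing. Put $\nu=\varrho/\sinh^2r$. Since $0<c-r/\sinh^2r<1$, we have $\nu<Y<1+\nu$. By \eqref{H}, $\int_0^1xY\,dx=1$, and therefore
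\begin{equation}\label{mass}
H\leq1,\qquad\int_0^\infty\nu F\,dr\leq1,\qquad H(x)=\int_x^1\xi(3\xi-Y)\,d\xi\geq H_0(x)-\int_{r(x)}^\infty\nu F\,dr .
\end{equation}

By \eqref{Pbounds}, the functions $P$ under consideration are uniformly bounded and equicontinuous, with $P(0)=0$. So there is $\epsilon>0$ such that $P(x)<-\frac12$ implies $x\geq\epsilon$ and $P\leq0$ on $[x-\epsilon,x]$. At such a point $F(x)\geq\epsilon^2/2$, by \eqref{ode}. Since $dr=x\,dx/F$, the set $\{P<-\frac12\}$ has $dr$-measure at most $\epsilon^{-2}$. Now \eqref{logF} gives
\[
F(r)\lesssim e^{3(r-s)/2}F(s)\qquad(1\leq s\leq r).
\]
For $r\geq2$ we deduce, using the first two inequalities in \eqref{mass}, that
\[
F(r)\varrho(r)=F(r)\varrho(1)+\int_1^rH(s)\frac{F(r)}{F(s)}\,ds\lesssim e^{3r/2}\int_1^2F\varrho\,ds+e^{3r/2}\lesssim e^{3r/2}.
\]
Thus $\nu F\lesssim e^{-r/2}$, and the lemma follows from the last inequality in \eqref{mass}.
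\end{proof}

\begin{lemma}\label{lemC}
There is $\mu_0\in(0,1)$ such that $B(S)\geq84$ whenever $\|S\|_0^2\leq84$ and $\mu_0\leq\mu(S)<1$.
\end{lemma}

\begin{proof}
Otherwise there are $S_j\in\mathcal U$ with $\|S_j\|_0^2\leq84$, $\mu(S_j)\to1$ and $B(S_j)<84$. We may assume that $S_j\to S$ weakly in $L^2(x^2(1-x)dx)$, so that $P_j\to P$ uniformly. The limit function $F_0$ is nonnegative and vanishes at some $a\in[0,1)$. Also $F_0'(a)=0$: this is automatic if $a=0$, and otherwise $a$ is an interior minimum.

For $\xi\geq a$ we have $F_0(\xi)\lesssim\xi^2-a^2$. As $F_j\leq F_{0,j}$, Fatou's lemma gives $r_j(x)\to\infty$ for every $x>a$. We apply Lemma \ref{lemB} on compact subintervals of $(a,1)$ and use $H_j\geq0$ elsewhere. Weak lower semicontinuity then gives
\begin{equation}\label{84}
\int_a^1H_0S^2\,dx\leq84 .
\end{equation}

Let
\[
k(x)=\frac13(x-a)(1-x)\Bigl(x+\frac a{1+a}\Bigr),\qquad x_*=\frac{2(1+a+a^2)}{3(1+a)} .
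\]
Then $k'=x(x_*-x)$. With $R=2p+\delta$ we have $R'=S$ and $xR=1-F_0''$. Integrating by parts, and using $F_0(a)=F_0'(a)=F_0(1)=0$ and $F_0'(1)=-2$, we obtain
\[
\int_a^1kS\,dx=\int_a^1(x-x_*)(1-F_0'')\,dx=\frac{(1-a)(3+10a-a^2)}{6(1+a)}\geq\frac{1-a^2}2 .
\]
On $[a,1]$ we have $0\leq3k\leq(x^2-a^2)(1-x)\leq(1-a^2)x^2(1-x)$. Hence $\int_a^1x^2(1-x)|S|\,dx\geq\frac32$. Since $\int_0^1x^3(1-x)\,dx=\frac1{20}$, the Cauchy--Schwarz inequality gives $\int_a^1x(1-x)S^2dx\geq45$. Finally, $H_0\geq\frac12(1+2\sqrt2)\,x(1-x)$. So the left side of \eqref{84} is at least $\frac{45}2(1+2\sqrt2)>86$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{exist}}\label{S43}
Fix $\mu_1\in(\mu_0,1)$ and put
\[
\mathcal N(S)=\max\bigl\{\|S\|_0/\sqrt{84},\ \mu(S)/\mu_1\bigr\},\qquad\mathcal K=\{S\in\mathcal H:\mathcal N(S)\leq1\}\subset\mathcal U .
\]
The function $\mathcal N$ is convex, Lipschitz and positively homogeneous. Choose $0<\theta_0<\theta_1<1$ with $84\,\theta_0^2\geq83$ and $\theta_0\mu_1\geq\mu_0$. By Lemmas \ref{lemA} and \ref{lemC}, $B\geq83$ where $\theta_0\leq\mathcal N\leq1$. So \eqref{AR} gives
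\begin{equation}\label{exit}
dE(S)S\leq-0.4\qquad\text{if }\theta_0\leq\mathcal N(S)\leq1\text{ and }E(S)\leq13.7 .
\end{equation}

\textbf{Step 1.} \emph{Compactness.} On $\mathcal K$ we have $F\gtrsim x(1-x)$ by Lemma \ref{profile}, and the second integral in \eqref{E} is bounded by Lemma \ref{bounds}. Hence the sublevel sets of $E|_{\mathcal K}$ are bounded in $\mathcal H$.

Suppose that $S_j\in\mathcal K$, $E(S_j)$ is bounded and $dE(S_j)\to0$. A subsequence converges weakly in $\mathcal H$ to some $S\in\mathcal K$, and $P_j\to P$ uniformly. By Lemma \ref{profile}, both $F_j-F$ and the derivative of $F$ at $S_j$ in the direction $S_j-S$ are $o(1)\,x(1-x)$, uniformly in $x$. Using dominated convergence in the second integral of \eqref{E}, we find
\[
dE(S_j)(S_j-S)=\int_0^1F\,(S_j-S)^2\,dx+o(1).
\]
Thus $S_j\to S$ in $\mathcal H$, and $S$ is a critical point.

\textbf{Step 2.} \emph{The minimax level.} Consider the continuous paths in $\{\mathcal N\leq\theta_1\}$ that join $0$ to $\{\mathcal N=\theta_1\}$. Let $\beta$ be the infimum, over these paths, of the maximum of $E$. Near $0$ we have $E(S)\gtrsim\|S\|_{\mathcal H}^2$, since the cubic terms are $O(\|S\|^3_{\mathcal H})$. Hence $\beta>0$.

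For an upper bound we use the ray $S=4tx$, $t\geq0$. Along it,
\[
\delta=tx^2,\qquad p=3-\frac t2(1-x^2),\qquad F_0=H_0-\frac t2\Bigl(\frac{1-x^3}3-\frac{1-x^5}5\Bigr).
\]
As long as the ray stays in $\mathcal U$ we have $F\leq F_0$, and therefore
\[
E\leq\Bigl(\frac45t^2-\frac{t^3}{18}\Bigr)+\Bigl(\frac{t^2}{12}-\frac{t^3}{288}-\frac{t^3}{36}\Bigr)=\frac{53}{60}t^2-\frac{25}{288}t^3\leq\frac4{27}\Bigl(\frac{53}{60}\Bigr)^3\Bigl(\frac{288}{25}\Bigr)^2<13.6 .
\]
So $0<\beta<13.6$.

\textbf{Step 3.} \emph{Deformation.} Suppose that $E$ has no critical point in $\mathcal K$ at the level $\beta$. By Step 1 there is $\epsilon>0$, with $2\epsilon<\min\{\beta,0.1\}$, such that $\|dE\|\geq\epsilon$ on the bounded set $\mathcal K\cap\{|E-\beta|\leq2\epsilon\}$. Patch a negative pseudo-gradient field on $\{\mathcal N<\theta_1\}$ with the field $3S$ on $\{\mathcal N>\theta_0\}$, and cut off by a function of $E$. In view of \eqref{exit}, this produces a bounded, locally Lipschitz vector field $X$ on $\{\mathcal N<1\}$ such that
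\begin{itemize}
\item $dE(X)\leq0$ everywhere, and $dE(X)\leq-1$ where $|E-\beta|\leq\epsilon$;
\item $X=0$ where $|E-\beta|\geq2\epsilon$;
\item $X(S)$ is a nonnegative multiple of $S$ where $\mathcal N(S)\geq\theta_1$.
\end{itemize}
Since $X$ is bounded and $\mathcal N$ is Lipschitz, the flow of $X$ is defined on $\{\mathcal N\leq\theta_1\}$ up to some time $\tau>0$. Take an admissible path on which $E\leq\beta+\min\{\epsilon,\tau/2\}$, and apply the flow for time $\tau$. The new path starts at $0$, ends in $\{\mathcal N\geq\theta_1\}$, and satisfies $E\leq\beta-\min\{\epsilon,\tau/2\}$. Its initial part, up to the first point with $\mathcal N=\theta_1$, is admissible. This contradicts the definition of $\beta$ and proves Proposition \ref{exist}. \qed

\subsection{Conclusion of the proofs}
We first treat $m=3$, $n=2$. Let $S$ be the critical point of Proposition \ref{exist}, and let $\omega$ and $f$ be given by Proposition \ref{regular}. Let $\phi$ be a smooth function of $r$ with compact support in $(0,\infty)$. For small $t$, the forms $\omega+t\,\ddb\phi$ define a $C^1$ path $S_t$ in $\mathcal U$ through $S$, and $\mathcal I(\omega+t\,\ddb\phi)=\kappa_0(\frac{33}2+E(S_t))$. Hence $\int\phi\,\mathcal Q\,dv=0$ by Theorem \ref{thm3}. As $\mathcal Q$ is continuous and $\mathrm{SO}(3)$-invariant, $\mathcal Q=0$, and $\omega$ is obstruction flat. Since $E(S)>0$, we have $R'=S\neq0$, so the scalar curvature is not constant.

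The equation $\mathcal Q=0$ is an analytic elliptic equation of order ten for a local K\"ahler potential; its linearization has principal part $\Delta^5$. Hence $\omega$ is real analytic \cite{Mo}.

The metric $|z|^2e^f$ on the tautological bundle $L$ is negative and induces $\omega$. The complement of the zero section of $L$ is $\C^3\setminus\{0\}$, and there $S(L)$ is the hypersurface \eqref{domain}. It is strongly pseudoconvex, real analytic and obstruction flat. It is a radial graph over the unit sphere, so it bounds a complete circular domain $\Omega_3$ satisfying (1) and (2) of Theorem \ref{thm1}.

Now let $m>3$, and let $u\in C^\infty(\overline{\Omega_3})$ be the Cheng--Yau solution of $\Omega_3$. We use a Hartogs construction whose rank one case appears in \cite[\S2.4]{EXX}. Set
\[
\tilde u(z,w)=u(z)-|w|^2,\qquad\Omega_m=\{(z,w)\in\Omega_3\times\C^{m-3}:\tilde u>0\}.
\]
Taking the Schur complement of the $w$-block in \eqref{MA} gives $J(\tilde u)=J(u)=1$. By uniqueness $u$ is circular, and $-\log u$ is plurisubharmonic, so $u$ is nonincreasing along rays from the origin. Also $u$ is a defining function of $\Omega_3$, because $J(u)=1$. Therefore $\Omega_m$ is complete circular, and the radial derivative of $\tilde u$ is negative on $\partial\Omega_m$. So $\partial\Omega_m$ is a smooth radial graph over the sphere.

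Since $J(\tilde u)=1$, the Levi form of $\partial\Omega_m$ is nondegenerate. The boundary is connected and has a strongly convex point, so it is strongly pseudoconvex. It is obstruction flat because $\tilde u$ is a smooth defining function with $J(\tilde u)=1$. This proves (1) and (2) for $\Omega_m$.

The boundary of $\Omega_m$ is the circle bundle of a negative metric on the tautological bundle over $\CP^{m-1}$. The induced K\"ahler metric $g_m$ is obstruction flat and lies in the Fubini--Study class. If its scalar curvature were constant, it would be K\"ahler--Einstein, hence the pullback of the Fubini--Study metric by an automorphism \cite{BM}. Then $\Omega_m$ would be a linear image of the ball. So would its slice $\Omega_3$, and $\omega$ would have constant scalar curvature, which is false. This proves Theorem \ref{thm2}.

Finally, if the circle bundle over a compact K\"ahler manifold of dimension at least two is spherical, then the metric is Bochner flat \cite{We} and hence locally symmetric \cite[Corollary 4.17]{Br}; see also \cite[Proposition 1.12]{EXX}. In particular its scalar curvature is constant. Thus $\partial\Omega_m$ is not spherical for any $m\geq3$. By Fefferman's extension theorem \cite{Fe74}, $\Omega_m$ is not biholomorphic to the ball. This proves Theorem \ref{thm1}. \qed

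\section{Appendix: Regularity of critical points}

We prove Proposition \ref{regular}. Let $S\in\mathcal U$ be a critical point of $E$, and let $G$ and $T$ be as in \eqref{GT}. We repeatedly use the following elementary fact. If $\chi\in C^j[0,b]$ and $k\geq0$, then $s^{-k-1}\int_0^s\xi^k\chi\,d\xi$ is $C^j$ and $s^{-k}\int_0^s\xi^k\chi\,d\xi$ is $C^{j+1}$ on $[0,b]$.

\subsection{The Euler--Lagrange equations}
In this appendix a dot denotes an arbitrary variation. If $\dot P\in C[0,1]$ vanishes at both ends, then $\dot F$ is the unique solution of
\begin{equation}\label{lin}
\dot F'=-\frac{x\,\dot r}{\sinh^2r}-x\dot P,\qquad\dot r=-\int_0^x\frac{\xi\dot F}{F^2}\,d\xi
\end{equation}
with $\dot F/(x(1-x))$ continuous on $[0,1]$. By Lemma \ref{profile} and the Riesz representation theorem, there is a finite measure on $(0,1)$, which we write as $xU\,dx$, such that
\begin{equation}\label{riesz}
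\frac12\int_0^1S^2\dot F\,dx=\int_0^1xU\dot P\,dx .
\end{equation}
Any $\dot r\in C_c^\infty(0,1)$ determines $\dot F$ and $\dot P$ through \eqref{lin}. Inserting them in \eqref{riesz} gives, in the sense of distributions,
\begin{equation}\label{UN}
U'=\frac{S^2}2+\frac{xN}{F^2},\qquad N'=\frac{xU}{\sinh^2r},
\end{equation}
where the first equation defines $N$. In particular $U$ and $N$ are locally absolutely continuous. Testing $dE(S)=0$ with $\dot\delta\in C_c^\infty(0,1)$ gives
\begin{equation}\label{EL}
\Bigl(\frac{FS}{x^2}\Bigr)'=\frac{(p-2\delta)\delta}{3x}-\frac1{x^3}\int_0^x\Bigl(\frac{\xi\delta^2}6+\xi^2U\Bigr)d\xi .
\end{equation}
By \eqref{ode}, \eqref{dpP}, \eqref{UN} and \eqref{EL}, all these functions are smooth on $(0,1)$.

\subsection{The end $x=1$}
By Lemma \ref{bounds}, the right side of \eqref{EL} is $O((1-x)^{-1/2})$. So $FS$ has a limit at $1$, which is zero because $S\in\mathcal H$. Hence $S=O((1-x)^{-1/2})$, and $\delta$ is continuous at $1$. By \eqref{EL} again, $S$ is continuous at $1$.

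Put $\tilde G=G/(1-x^2)$ and $\tilde T=(1-T^2)/(1-x^2)$. By \eqref{GT},
\begin{equation}\label{tilde}
\tilde G=\frac1{1-x^2}\int_x^1\xi\Bigl(\frac PT-1\Bigr)d\xi,\qquad(\log\tilde T)'=\frac{2x(\tilde G-1)}{(1-x^2)\tilde G},\qquad(T^2)'=\frac{2x\tilde T}{\tilde G}.
\end{equation}
Both $1-T$ and $P-3$ are $O((1-x)^\epsilon)$ for some $\epsilon>0$, and hence so is $\tilde G-1$. Thus $\tilde T$ is continuous and positive at $1$, and $T$ is $C^1$ there. If $P$ and $T$ are $C^i$ near $1$, with $i\geq1$, then by \eqref{tilde} so are $\tilde G$ and $\tilde T$, and $T$ is $C^{i+1}$. It follows that $\tilde G$, $\tilde T$ and $T$ are at least as smooth as $P$.

Since $U$ is integrable near $1$, \eqref{UN} shows that $N$ has a limit at $1$ and that this limit is zero. As $\sinh^{-2}r=O(1-x)$, we obtain from \eqref{UN} successively that $N=O(1-x)$, that $U=O(|\log(1-x)|)$, that $N=O((1-x)^2|\log(1-x)|)$, and that $U$ is continuous at $1$.

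Suppose that $S$ and $U$ are $C^j$ near $1$. Then $\delta$, $P$, $\tilde G$, $\tilde T$ and $F/(1-x)$ are $C^{j+1}$, and $N/(1-x)^2$ is $C^j$. By \eqref{UN} and \eqref{EL}, $U$ and $S$ are $C^{j+1}$. So all these functions are smooth up to $x=1$.

\subsection{The end $x=0$}
By Lemma \ref{bounds} and the integrability of $xU$, the right side of \eqref{EL} is $O(x^{-2})$. Hence $S$ is bounded near $0$, $\delta=O(x)$, and $p$ is bounded. With $\theta=F'(0)$, it follows from \eqref{GT} that each of $F/x$, $F'$ and $x/\sinh r$ equals $\theta+O(x^2)$.

Put $t=\tanh(r/2)$, $\hat N=N\sinh r/F$, $U_+=(U+\hat N)/t$ and $U_-=t\,(U-\hat N)$. Then \eqref{UN} becomes
\begin{equation}\label{Upm}
U_+'=\frac1t\Bigl(\frac{S^2}2+\frac{xP}F\hat N\Bigr),\qquad U_-'=t\Bigl(\frac{S^2}2-\frac{xP}F\hat N\Bigr),\qquad 2\hat N=tU_+-\frac{U_-}t .
\end{equation}
Here $t\asymp x$ and $xP/F=O(x)$, so
\[
|U_+'|\lesssim x|U_+|+\frac{1+|U_-|}{x},\qquad |U_-'|\lesssim x\,(1+|U_+|+|U_-|).
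\]
By Gronwall's inequality, $U_+=O(|\log x|)$ and $U_-$ has a limit $U_-(0)$.

We claim that $U_-(0)=0$. Take a smooth $\dot r$ that equals $x$ near $0$ and vanishes near $1$. Near $0$, \eqref{lin} gives $\dot F=-F^2/x$ and $\dot P=O(x)$, so \eqref{riesz} applies. By \eqref{lin} and \eqref{UN},
\[
(U\dot F+N\dot r)'=\tfrac12S^2\dot F-xU\dot P .
\]
Hence $U\dot F+N\dot r\to0$ as $x\to0$. This limit equals $-2\theta^3U_-(0)$, which proves the claim.

It follows that $U$ and $\hat N$ are $O(x\log^2x)$. Then \eqref{EL} gives $S=O(x)$, and \eqref{Upm} shows that $U/x$ and $\hat N/x$ are bounded.

Let $\mathcal C^j$ denote the functions that are $C^j$ in the variable $X=x^2$ near $X=0$. Suppose that $S/x$, $U/x$ and $\hat N/x$ lie in $\mathcal C^j$. By \eqref{dpP}, $\delta/X\in\mathcal C^j$ and $p\in\mathcal C^{j+1}$. The equations
\[
\frac{dG}{dX}=\frac12\Bigl(1-p\,\frac xT\Bigr),\qquad\frac{T^2}{X}=\frac1X\Bigl(1-\exp\Bigl(-\int_0^X\frac{dX}G\Bigr)\Bigr)
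\]
show that $G$ and $T/x$ lie in $\mathcal C^{j+1}$, and so do $F/x$ and $t/x$. By \eqref{Upm}, $U_+$ and $U_-/X$ lie in $\mathcal C^{j+1}$, and by \eqref{EL} so does $FS/x^2$. Thus $S/x$, $U/x$ and $\hat N/x$ lie in $\mathcal C^{j+1}$. The same steps lead from boundedness to continuity, which starts the induction. Hence $G$ and $T/x$ are smooth functions of $X$.

\subsection{The K\"ahler form}
We have shown that $\tilde G$, $\tilde T$ and $x/T$ are smooth positive functions of $X\in[0,1]$. The function $s=1-T^2=\cosh^{-2}r$ satisfies $ds/dX=-\tilde T/\tilde G$, so $X\mapsto s$ is a diffeomorphism of $[0,1]$. Define $\varphi$ by $\varphi_r=x$, and put $f=\varphi-\log\cosh r$. Then
\[
\frac{df}{ds}=\frac{1-x/T}{2s}.
\]
This is smooth on $[0,1]$, because $x/T=1$ at $s=0$. So $\omega=\omega_{FS}+\ddb f(s)$ is a smooth form on $\CP^2$. By \eqref{hess}, its eigenvalues relative to $\omega_{FS}$ are $x/T$ and $(T/x)\,\tilde G/\tilde T$. Both are bounded below by a positive constant, so $\omega$ is a K\"ahler form. By construction $\varphi_r\varphi_{rr}=F$, and hence $\omega$ gives rise to the given $P$ and $S$. This proves Proposition \ref{regular}. \qed

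\begin{thebibliography}{99}

\bibitem{AR} A. Ambrosetti and P. H. Rabinowitz, \emph{Dual variational methods in critical point theory and applications}, J. Funct. Anal. 14 (1973), 349--381.

\bibitem{BM} S. Bando and T. Mabuchi, \emph{Uniqueness of Einstein K\"ahler metrics modulo connected group actions}, Adv. Stud. Pure Math. 10 (1987), 11--40.

\bibitem{Br} R. L. Bryant, \emph{Bochner--K\"ahler metrics}, J. Amer. Math. Soc. 14 (2001), 623--715.

\bibitem{CaY} J. S. Case and P. Yang, \emph{A Paneitz-type operator for CR pluriharmonic functions}, arXiv:1309.2528.

\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on noncompact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. 33 (1980), 507--544.

\bibitem{CE1} S. N. Curry and P. Ebenfelt, \emph{Bounded strictly pseudoconvex domains in $\C^2$ with obstruction flat boundary}, arXiv:1803.09053.

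\bibitem{CE2} S. N. Curry and P. Ebenfelt, \emph{Bounded strictly pseudoconvex domains in $\C^2$ with obstruction flat boundary II}, arXiv:1810.05362.

\bibitem{CE3} S. N. Curry and P. Ebenfelt, \emph{Obstruction flat rigidity of the CR $3$-sphere}, arXiv:2104.01223.

\bibitem{Eb} P. Ebenfelt, \emph{The log term in the Bergman and Szeg\H{o} kernels in strictly pseudoconvex domains in $\C^2$}, Doc. Math. 23 (2018).

\bibitem{EXX} P. Ebenfelt, M. Xiao and H. Xu, \emph{K\"ahler--Einstein metrics and obstruction flatness of circle bundles}, arXiv:2208.13367.

\bibitem{Fe74} C. Fefferman, \emph{The Bergman kernel and biholomorphic mappings of pseudoconvex domains}, Invent. Math. 26 (1974), 1--65.

\bibitem{Fe76} C. Fefferman, \emph{Monge--Amp\`ere equations, the Bergman kernel, and geometry of pseudoconvex domains}, Ann. of Math. 103 (1976), 395--416.

\bibitem{Gr} C. R. Graham, \emph{Higher asymptotics of the complex Monge--Amp\`ere equation}, Compositio Math. 64 (1987), 133--155.

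\bibitem{GKLS} J. Gregorovic, I. Kossovskiy, S.-Y. Li and K. Shi, \emph{Strong Ramadanov conjecture for real ellipsoids in $\C^2$: two approaches}, arXiv:2607.23185.

\bibitem{Hi} K. Hirachi, \emph{$Q$-prime curvature on CR manifolds}, arXiv:1302.0489.

\bibitem{HMM} K. Hirachi, T. Marugame and Y. Matsumoto, \emph{Variation of total $Q$-prime curvature on CR manifolds}, arXiv:1510.03221.

\bibitem{LM} J. M. Lee and R. Melrose, \emph{Boundary behaviour of the complex Monge--Amp\`ere equation}, Acta Math. 148 (1982), 159--192.

\bibitem{LS} C. Li and S. Sun, \emph{Conical K\"ahler--Einstein metrics revisited}, Comm. Math. Phys. 331 (2014), 927--973.

\bibitem{Mo} C. B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I}, Amer. J. Math. 80 (1958), 198--218.

\bibitem{PP} H. Pedersen and Y. S. Poon, \emph{Hamiltonian constructions of K\"ahler--Einstein metrics and K\"ahler metrics of constant scalar curvature}, Comm. Math. Phys. 136 (1991), 309--326.

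\bibitem{St} M. B. Stenzel, \emph{Ricci-flat metrics on the complexification of a compact rank one symmetric space}, Manuscripta Math. 80 (1993), 151--163.

\bibitem{Ta} Y. Takeuchi, \emph{Ambient constructions for Sasakian $\eta$-Einstein manifolds}, arXiv:1706.03164.

\bibitem{We} S. M. Webster, \emph{On the pseudo-conformal geometry of a K\"ahler manifold}, Math. Z. 157 (1977), 265--270.

\bibitem{Xi} M. Xiao, \emph{A new Poincar\'e type rigidity phenomenon with applications}, arXiv:2309.13768.

\end{thebibliography}

\end{document}
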